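\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=(\arabic*),font=\normalfont}
\setlist[description]{font=\normalfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\Adm}{\mathcal{H}}
\newcommand{\Amin}{A_{\min}}
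\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title{Lusternik--Schnirelmann theory, lifts of tori\\ and the Lagrangian capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an elementary proof that the Lagrangian capacity of a convex or concave toric domain equals its diagonal, in every dimension. Pereira proved this assuming a virtual perturbation scheme for linearized contact homology, and Faisal--Li proved it unconditionally using chain level string topology. The present proof uses no holomorphic curves, no Floer theory and no known value of any capacity. Ellipsoids are handled by a minimax argument on trigonometric polynomials. The general case is reduced to ellipsoids of higher dimension by an explicit construction of Lagrangian tori.
\end{abstract}

\section{Introduction}

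\subsection{The Lagrangian capacity}

The standard \textbf{symplectic form} of $\CC^n$ is $\omega=\dd\lambda$, where $\lambda_z(v)=\frac12\langle iz,v\rangle$ and $\langle\cdot,\cdot\rangle$ is the real inner product. A \textbf{Lagrangian torus} is an embedded $n$-torus $L\subset\CC^n$ on which $\omega$ vanishes. If $L\subset X\subset\CC^n$, the \textbf{minimal symplectic area} of $L$ is
\[
 \Amin(L)\coloneqq\inf\{\omega(\sigma)\mid\sigma\in\pi_2(X,L),\ \omega(\sigma)>0\}.
\]
The \textbf{Lagrangian capacity} $c_L(X)$ is the supremum of $\Amin(L)$ over all Lagrangian tori $L\subset X$. A single torus gives a lower bound for $c_L(X)$. For an upper bound, one has to find a disk of small positive area on every torus in $X$.

Let $\mu(z)\coloneqq\pi(|z_1|^2,\dots,|z_n|^2)$. A \textbf{toric domain} is a set $X_\Omega\coloneqq\mu^{-1}(\Omega)$, where $\Omega$ is a compact neighbourhood of $0$ in $\R^n_{\geq0}$. It is \textbf{convex} if $\hat\Omega\coloneqq\{x\in\R^n\mid(|x_1|,\dots,|x_n|)\in\Omega\}$ is convex, and \textbf{concave} if $\R^n_{\geq0}\setminus\Omega$ is convex. Its \textbf{diagonal} is $\delta_\Omega\coloneqq\sup\{a\mid(a,\dots,a)\in\Omega\}$.

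\subsection{Historical remarks}

Cieliebak--Mohnke \cite{CM18} introduced $c_L$, computed it for balls by neck stretching, and conjectured its value for ellipsoids. They also asked how it relates to the growth of the Ekeland--Hofer capacities \cite{EH90}. Pereira \cite{Per22} proved $c_L(X_\Omega)=\delta_\Omega$ for convex toric domains in $\CC^2$. Assuming a virtual perturbation scheme, he proved it for all convex or concave toric domains. His argument passes through the McDuff--Siegel capacities and linearized contact homology, and ends with a computation by Gutt--Hutchings \cite{GH18} in equivariant symplectic homology.

Faisal--Li \cite{FL26} gave an unconditional proof, which is the only one we know of. They bound $c_L$ by the Gutt--Hutchings capacities, using moduli spaces of holomorphic disks and Floer solutions together with an $L_\infty$-structure from equivariant string topology. Their method also treats aspherical Lagrangians in Liouville domains and produces holomorphic disks. We do not recover those further results.

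\subsection{Main results}

Our purpose is to give a short proof of the theorem of Pereira and Faisal--Li.

\begin{restated}{Theorem \ref{thm:main}}
Every convex or concave toric domain $X_\Omega\subset\CC^n$ satisfies $c_L(X_\Omega)=\delta_\Omega$.
\end{restated}

There are two steps. The first one counts elements of the \textbf{period group} $\Gamma(L)\coloneqq\{\int_\gamma\lambda\mid\gamma\in\pi_1(L)\}\subset\R$, and settles the case of ellipsoids.

\begin{restated}{Theorem \ref{thm:count}}
Let $\beta_1,\dots,\beta_n\in\R_{>0}\setminus\Z$ and let $L\subset\CC^n$ be a Lagrangian torus on which $\sum_j\beta_j\mu_j<T$. Then $[0,T]$ contains at least $\sum_j\lfloor\beta_j\rfloor$ elements of $\Gamma(L)$.
\end{restated}

The second step applies this in higher dimensions to obtain the upper bound in general.

\begin{restated}{Theorem \ref{thm:maxmin}}
Every Lagrangian torus $L\subset\CC^n$ satisfies $\Amin(L)\leq\max_{L}\min_j\mu_j$.
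\end{restated}

Besides textbook analysis, the proofs rely only on the Lagrangian neighbourhood theorem and on the Euler class of a sum of line bundles over projective space.

\subsection{Proof sketches}

For Theorem \ref{thm:count}, we take a Hamiltonian which near $L$ is a steep cone with its tip along $L$. The action functional has $r=\sum_j\lfloor\beta_j\rfloor$ minimax values $c_1\leq\dots\leq c_r$ in $[0,T]$. For most slopes of the cone, these values belong to $\Gamma(L)$. They are distinct for the following reason. The relevant loops are noncontractible in a neighbourhood of the torus, and the mean value of an angle coordinate maps such loops equivariantly to a circle. So they form a set of $S^1$-index one, which can account for only one minimax value at each level.

The tools in this step are classical. The $c_k$ are a version of the minimax values of Ekeland--Hofer \cite{EH90}, defined with Benci's index \cite{Ben81} (see also \cite{FR78}) and with finite dimensional approximations as in Rabinowitz \cite{Rab78}. Studying a Lagrangian torus through Hamiltonians built from its flat metric is an idea of Viterbo \cite{Vit90}. The choice of the slope is an instance of Struwe's monotonicity trick \cite{Str90}. What we add is the index one observation, and the resulting uniform gap between minimax values (Proposition \ref{prp:gap}).

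For Theorem \ref{thm:maxmin}, we lift $L$ to a torus in $(\CC^n)^{m+1}$ with the same periods, on which all $m+1$ factors have the same value of $\mu$. A Hamiltonian flow reads this value from one factor, and moves a small coordinate to the first position in each of the other $m$ factors. At any given point, this fails in at most $n$ factors. Hence the average of $\mu_1$ over the $m$ factors is small, and the bound for ellipsoids applies.

Lifting Lagrangians through a toric reduction is a known technique \cite{AM13}. Faisal \cite{Fai26} combines it with \cite{FL26} to prove an inequality of the same shape for closed toric manifolds. Our Lemma \ref{lem:push} is a variant of the disk embeddings of Traynor \cite{Tra95} and Schlenk \cite{Sch05}, and the cut-off Hamiltonian we use resembles the lifting step in symplectic folding \cite{Sch05}.

\subsection{Outline of the paper}

\textbf{Section \ref{sec:tori}} fixes conventions and proves two elementary lemmas. \textbf{Section \ref{sec:index}} introduces the $S^1$-index. \textbf{Section \ref{sec:action}} contains all of the analysis. \textbf{Section \ref{sec:computations}} proves the three theorems above.

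\section{Lagrangian tori and toric domains}
\label{sec:tori}

We write $S^1=\R/\Z$ and $\TT^n=\R^n/\Z^n$. The Hamiltonian vector field of $H$ is $X_H=i\nabla H$. In coordinates with $\omega=\sum_j\dd p_j\wedge\dd q_j$, its flow is given by $\dot q=\partial_pH$ and $\dot p=-\partial_qH$. On $(\CC^*)^n$ we use the coordinates $(x,\theta)\in\R^n_{>0}\times\TT^n$ defined by $z_j=\sqrt{x_j/\pi}\,e^{2\pi i\theta_j}$. Then $x=\mu(z)$ and $\lambda=\sum_jx_j\,\dd\theta_j$.

For $\gamma\in\pi_1(L)$, write $\lambda(\gamma)\coloneqq\int_\gamma\lambda$. If $L$ lies in a contractible set $X\subset\CC^n$, then Stokes' theorem gives
\begin{equation}\label{eq:amin}
 \Amin(L)=\inf\big(\Gamma(L)\cap\R_{>0}\big),
\end{equation}
independently of $X$. When no $X$ is mentioned, we mean $X=\CC^n$. A symplectomorphism $\psi$ of $\CC^n$ preserves period groups, because $\psi^*\lambda-\lambda$ is exact.

\begin{lemma}\label{lem:down}
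Let $X_\Omega$ be a convex or concave toric domain. If $y\in\Omega$ and $0\leq x_j\leq y_j$ for all $j$, then $x\in\Omega$. In particular, $X_\Omega$ is contractible and $\min_j\mu_j\leq\delta_\Omega$ on $X_\Omega$.
\end{lemma}
\begin{proof}
In the convex case, $x$ lies in the convex hull of the points $(\pm y_1,\dots,\pm y_n)\in\hat\Omega$. In the concave case, suppose that $x\notin\Omega$. The ray from $x$ through $y$ stays in $\R^n_{\geq0}$ and eventually leaves $\Omega$. So $y$ lies between two points of the convex set $\R^n_{\geq0}\setminus\Omega$, a contradiction. It follows that $X_\Omega$ is star-shaped, and that $(\min_jy_j)(1,\dots,1)\in\Omega$ for all $y\in\Omega$.
\end{proof}

The next lemma will be used to move a torus off the coordinate hyperplanes.

\begin{lemma}\label{lem:push}
For all $R,\varepsilon>0$ there is a symplectomorphism $\sigma$ of $\CC$ such that $|\sigma(z)|\leq|z|+\varepsilon$ for all $z$, and $\sigma(z)\neq0$ whenever $\pi|z|^2<R$.
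\end{lemma}
\begin{proof}
Let $\eta\coloneqq\pi\varepsilon^2/4$. Choose a smooth $f\colon S^1\to\R$ with $f(0)=0$, $f'(0)=R$ and $f'\geq-\eta$. Choose a smooth $\chi\colon\R_{\geq0}\to[0,1]$ which is $0$ near $0$ and $1$ on $[\eta,\infty)$. The flow of the Hamiltonian $\chi(x)f(\theta)$ is given by
\[
 \dot x=-\chi(x)f'(\theta),\qquad\dot\theta=\chi'(x)f(\theta).
\]
It is complete, since $\dot x$ is bounded. As $\dot x\leq\eta$, the time one map $\phi$ satisfies $|\phi(z)|\leq|z|+\varepsilon/2$. The point $z_*$ with $(x,\theta)=(R,0)$ stays on the ray $\theta=0$ and moves by $\dot x=-R\chi(x)$. At time one it therefore has $x\leq\eta$, which means $|\phi(z_*)|\leq\varepsilon/2$. Take $\sigma\coloneqq\phi-\phi(z_*)$, which vanishes only at $z_*$.
\end{proof}

\section{Indices}
\label{sec:index}

The circle acts isometrically on $L^2(S^1,\CC^n)$ by $(\tau\cdot z)(t)=z(t+\tau)$. We denote the $L^2$-norm by $\|\cdot\|$ and write $z(t)=\sum_{\ell\in\Z}\hat z(\ell)e^{2\pi i\ell t}$. Let $E_N$ be the space of loops with frequencies $|\ell|\leq N$, and let $E_N^+$ be the space of loops with frequencies $1\leq\ell\leq N$.

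\begin{definition}[{cf.\ \cite{Ben81}}]
Let $S\subset L^2(S^1,\CC^n)$ be invariant. A continuous function $f\colon S\to\CC$ has \textbf{weight} $D\in\Z$ if $f(\tau\cdot z)=e^{2\pi iD\tau}f(z)$ for all $\tau$ and $z$. The \textbf{index} $\ind S\in\Z_{\geq0}\cup\{\infty\}$ is the least number of functions of positive weights on $S$ which have no common zero.
\end{definition}

For example, the Fourier coefficient $z\mapsto\hat z_j(\ell)$ has weight $\ell$.

\begin{lemma}\label{lem:index}
The index has the following properties.
\begin{description}
 \item[(Monotonicity)] If there is a continuous equivariant map $S\to S'$, then $\ind S\leq\ind S'$.
 \item[(Subadditivity)] If $S,S'\subset E_N$ are open and invariant, then $\ind(S\cup S')\leq\ind S+\ind S'$.
 \item[(Borsuk--Ulam)] $\ind(E_N^+\setminus\{0\})\geq nN$.
\end{description}
\end{lemma}
\begin{proof}
For monotonicity, pull back the functions. For subadditivity, multiply each function $f$ on $S$ by $\min\{1,\dist(\cdot,E_N\setminus S)\}/(1+|f|)$, extend it by zero, and do the same for $S'$.

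For the last property, let $\Sigma\subset\CC^{nN}$ be the unit sphere with the scalar action. The formula $\hat z_j(\ell)=(u_{j,\ell})^\ell$ defines an equivariant map $u\mapsto z$ from $\Sigma$ to $E_N^+\setminus\{0\}$. Hence functions of weights $D_1,\dots,D_m>0$ without common zero give a nowhere vanishing section of $\mathcal O(D_1)\oplus\dots\oplus\mathcal O(D_m)$ over $\CC P^{nN-1}$. The Euler class of this bundle is $D_1\cdots D_m$ times the $m$th power of the hyperplane class. It must vanish, so $m\geq nN$.
\end{proof}

\section{Action functional}
\label{sec:action}

In this section we fix $L$, $\beta_1,\dots,\beta_n$ and $T$ as in Theorem \ref{thm:count}, and we set
\[
 Q\coloneqq\sum_j\beta_j\mu_j,\qquad r\coloneqq\sum_j\lfloor\beta_j\rfloor.
\]
By the Lagrangian neighbourhood theorem, $L$ has an open neighbourhood $W$ with $\sup_WQ<T$ and an identification
\[
 W=\{(q,p)\in\TT^n\times\R^n\mid|p|<2\varepsilon\},\qquad L=\{p=0\},\qquad\omega=\sum_j\dd p_j\wedge\dd q_j.
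\]
A dilation of $\CC^n$ multiplies $\Gamma(L)$, $T$ and $\varepsilon$ by a common factor, and this does not affect Theorem \ref{thm:count}. So we assume that $\varepsilon=1$. Let $W_1\coloneqq\{|p|\leq1\}\subset W$. Every loop in $W$ has a \textbf{class} $\gamma\in\pi_1(L)=\Z^n$.

\subsection{Hamiltonians}

Smoothing the corner of $y\mapsto\max\{0,y-T\}$, we get a smooth convex function $g\colon\R\to\R$ which vanishes for $y\leq\sup_WQ$ and equals $y-T$ for large $y$. Let $G\coloneqq g\circ Q$. Then $G\geq\max\{0,Q-T\}$ and $G|_W=0$.

\begin{definition}
A \textbf{profile} is a continuous function $h\colon\R_{\geq0}\to\R_{\geq0}$ which is constant on $[1,\infty)$. Its Hamiltonian, and its \textbf{action functional} on loops of class $W^{1,2}$, are
\[
 H_h\coloneqq\begin{cases}h(|p|)&\text{on }W,\\ G+h(1)&\text{on }\CC^n\setminus W_1,\end{cases}
 \qquad
 \Act_h(z)\coloneqq\int_{S^1}z^*\lambda-\int_0^1H_h(z(t))\,\dd t.
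\]
For $s>T+1$, let $\Adm_s$ be the set of smooth profiles which vanish near $0$ and satisfy $0\leq h'\leq s$ and $h(1)\geq T+1$.
\end{definition}

\begin{lemma}\label{lem:actions}
Let $h\in\Adm_s$.
\begin{enumerate}
 \item If $z$ is a loop in $W$ of class $\gamma$ along which $p$ is constant, then
 \[
  \Act_h(z)=\lambda(\gamma)+\langle p,\gamma\rangle-h(|p|).
 \]
 If $z$ is also a $1$-periodic orbit of $H_h$, then $|\gamma|=h'(|p|)$ and $\langle p,\gamma\rangle=|p||\gamma|$.
 \item Every $1$-periodic orbit $z$ of $G$ satisfies $\int z^*\lambda-\int_0^1G(z)\,\dd t\leq T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): The form $\lambda-\sum_jp_j\,\dd q_j$ is closed on $W$ and restricts to $\lambda$ on $L$. This gives the action. An orbit has $\gamma=\dot q=h'(|p|)\,p/|p|$, to be read as $0$ if $p=0$.

(2): Along the orbit, $Q$ has a constant value $y\geq0$. Since $\lambda(X_Q)=Q$, the expression equals $yg'(y)-g(y)$. This is nondecreasing in $y\geq0$ by convexity, and equals $T$ for large $y$.
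\end{proof}

Note that $\int z^*\lambda=\pi\sum_\ell\ell\,|\hat z(\ell)|^2$. For $h\in\Adm_s$, the $L^2$-gradient of $\Act_h|_{E_N}$ is
\[
 \nabla_N\Act_h(z)=-i\big(\dot z-P_NX_{H_h}(z)\big),
\]
where $P_N$ is the orthogonal projection onto $E_N$. This vector field grows at most linearly, so it has a complete equivariant flow $\varphi^t$ on $E_N$. The action increases along the flow at the rate $\|\nabla_N\Act_h\|^2$.

\subsection{Compactness}

Fix $s>T+1$. Let $K$ be the set of Lipschitz loops $(q,p)$ in $W_1$ such that $p$ is constant and $|\dot q|\leq s$. By the Arzel\`a--Ascoli theorem, $K$ is compact in the uniform topology, which therefore agrees on $K$ with the $L^2$-topology. It is the disjoint union of two compact invariant sets: the set $K_0$ of loops of class $0$, and the set $K_*$ of loops of nonzero class. By Lemma \ref{lem:actions},
\begin{equation}\label{eq:contractible}
 \Act_h\leq0\quad\text{on }K_0,\qquad\text{for all }h\in\Adm_s.
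\end{equation}

\begin{lemma}\label{lem:compact}
Let $h_\nu\in\Adm_s$, $N_\nu\to\infty$ and $z_\nu\in E_{N_\nu}$ satisfy $\Act_{h_\nu}(z_\nu)\geq0$ and $\|\nabla_{N_\nu}\Act_{h_\nu}(z_\nu)\|\to0$. Then a subsequence of $(z_\nu)$ converges uniformly to some $z\in K$. If $h_\nu=h$ for all $\nu$, then $z$ is a $1$-periodic orbit of $H_h$ and $\Act_h(z_\nu)\to\Act_h(z)$ along the subsequence.
\end{lemma}
\begin{proof}
Write $H_\nu\coloneqq H_{h_\nu}$. The vector fields $X_{H_\nu}-X_Q$ are bounded uniformly in $\nu$, and $X_Q$ preserves each $E_N$. Hence $\|\dot z_\nu-X_Q(z_\nu)\|$ is bounded. The operator $z\mapsto\dot z-X_Q(z)$ multiplies $\hat z_j(\ell)$ by $2\pi i(\ell-\beta_j)$, and $\beta_j\notin\Z$. So $(z_\nu)$ is bounded in $W^{1,2}$. After passing to a subsequence, $z_\nu\to z$ uniformly and $\dot z_\nu\to\dot z$ weakly in $L^2$. In particular, $\int z_\nu^*\lambda\to\int z^*\lambda$.

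The loops $Y_\nu\coloneqq X_{H_\nu}(z_\nu)$ are uniformly bounded. Since $\|\dot z_\nu-P_{N_\nu}Y_\nu\|\to0$, each Fourier coefficient of $Y_\nu$ converges to that of $\dot z$. Thus $Y_\nu\to\dot z$ weakly. If $h_\nu=h$ for all $\nu$, this gives $\dot z=X_{H_h}(z)$, and the last assertion follows.

It remains to show that $z\in K$. On a compact interval in $z^{-1}(W)$, we have $\dd p(Y_\nu)=0$ and $|\dd q(Y_\nu)|\leq s$ for large $\nu$. Both conditions pass to the weak limit, because $z_\nu\to z$ uniformly. So on $z^{-1}(W)$ the function $p$ is locally constant and $|\dot q|\leq s$. If $z$ meets a torus $\{p=p_0\}\subset W_1$, the set of times at which it does so is open and closed, and hence $z\in K$.

Suppose instead that $z$ avoids $W_1$. Then so does $z_\nu$ for large $\nu$. Thus $Y_\nu=X_G(z_\nu)$, and $z$ is an orbit of $G$. Lemma \ref{lem:actions} gives $\limsup\Act_{h_\nu}(z_\nu)\leq T-(T+1)<0$, a contradiction.
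\end{proof}

Let $d(z)$ be the $L^2$-distance from $z$ to $K_*$. This function is invariant and $1$-Lipschitz.

\begin{lemma}\label{lem:shell}
There are $\rho,\kappa>0$ and $N_0$ such that:
\begin{enumerate}
 \item $\ind\{d<2\rho\}\leq1$;
 \item for all $h\in\Adm_s$, $N\geq N_0$ and $z\in E_N$ with $\Act_h(z)\geq0$ and $\rho\leq d(z)\leq2\rho$, we have $\|\nabla_N\Act_h(z)\|\geq\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D\coloneqq\lceil s\rceil!$. Given $z\in K_*$ of class $\gamma$, let $j$ be the first index with $\gamma_j\neq0$. Lift $q_j\circ z$ to a function $\tilde q_j\colon\R\to\R$, and define
\[
 f(z)\coloneqq\exp\Big(2\pi i\,\frac{D}{\gamma_j}\int_0^1\tilde q_j(t)\,\dd t\Big).
\]
Since $|\gamma_j|\leq s$, the number $D/\gamma_j$ is an integer, so $f(z)$ does not depend on the lift. The class is locally constant on $K_*$, so $f$ is continuous. As $\tilde q_j(t+1)=\tilde q_j(t)+\gamma_j$, replacing $z$ by $\tau\cdot z$ adds $\gamma_j\tau$ to the integral. Hence $f$ has weight $D$.

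By Tietze's theorem, $f$ extends to a bounded continuous function on $L^2(S^1,\CC^n)$. The average $z\mapsto\int_0^1e^{-2\pi iD\tau}f(\tau\cdot z)\,\dd\tau$ is a continuous extension of weight $D$. Since $K_*$ is compact, it has no zero in $\{d<2\rho\}$ for small $\rho$. This proves (1).

Shrink $\rho$ so that $d>2\rho$ on $K_0$. If (2) failed for all $\kappa$ and $N_0$, then Lemma \ref{lem:compact} would produce $z\in K=K_0\cup K_*$ with $\rho\leq d(z)\leq2\rho$, which is impossible.
\end{proof}

\subsection{Minimax values}

\begin{definition}
For a profile $h$ and $c>0$, let $S_h^N(c)\coloneqq\{z\in E_N\mid\Act_h(z)>c\}$. For $k=1,\dots,r$, the \textbf{minimax values} of $h$ are
\[
 c_k^N(h)\coloneqq\inf\{c>0\mid\ind S_h^N(c)\leq nN-k\},\qquad c_k(h)\coloneqq\limsup_{N\to\infty}c_k^N(h).
\]
\end{definition}

\begin{lemma}\label{lem:minimax}
The minimax values have the following properties.
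\begin{description}
 \item[(Bounds)] $0\leq c_1(h)\leq\dots\leq c_r(h)\leq T$.
 \item[(Monotonicity)] If $h_0\leq h_1+\varepsilon$ with $\varepsilon\geq0$, then $c_k(h_1)\leq c_k(h_0)+\varepsilon$. In particular, $c_k$ is continuous under uniform convergence.
 \item[(Positivity)] If $h\in\Adm_s$, then $c_1(h)>0$.
 \item[(Periodic orbits)] If $h\in\Adm_s$, then $c_k(h)=\Act_h(z)$ for a $1$-periodic orbit $z\in K$ of $H_h$.
\end{description}
\end{lemma}
\begin{proof}
In the bounds, only $c_r(h)\leq T$ needs an argument. Since $H_h\geq Q-T$,
\[
 \Act_h(z)\leq T+\pi\sum_{j,\ell}(\ell-\beta_j)|\hat z_j(\ell)|^2.
\]
So the functions $\hat z_j(\ell)$ with $\beta_j<\ell\leq N$ have no common zero on $S_h^N(T)$. Their weights are positive, and for large $N$ there are $nN-r$ of them.

Monotonicity follows from the inclusion $S_{h_1}^N(c+\varepsilon)\subset S_{h_0}^N(c)$.

For positivity, choose a point $z_0\in L$. The function $H_h$ vanishes near $z_0$ and grows quadratically, so $H_h(z_0+v)\leq C|v|^4$ for some $C$. For $y\in E_N^+$, the inequalities of Hausdorff--Young and H\"older give
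\[
 \int_0^1|y|^4\,\dd t\leq\Big(\sum_{\ell\geq1}|\hat y(\ell)|^{4/3}\Big)^3\leq\Big(\sum_{\ell\geq1}\ell\,|\hat y(\ell)|^2\Big)^2\sum_{\ell\geq1}\frac1{\ell^2}\leq\Big(\int y^*\lambda\Big)^2.
\]
Fix $0<\varepsilon<1/(2C)$. If $\int y^*\lambda=\varepsilon$, then $\Act_h(z_0+y)\geq\varepsilon-C\varepsilon^2>\varepsilon/2$. Rescaling $y$ and adding $z_0$ therefore maps $E_N^+\setminus\{0\}$ equivariantly into $S_h^N(\varepsilon/2)$. By Lemma \ref{lem:index}, $c_1^N(h)\geq\varepsilon/2$ for all $N$.

Finally, suppose that $c\coloneqq c_k(h)>0$ is not the action of an orbit in $K$. By Lemma \ref{lem:compact}, there is $\varepsilon\in(0,c)$ such that $\|\nabla_N\Act_h\|\geq\varepsilon$ on $E_N\cap\{|\Act_h-c|\leq\varepsilon\}$ for all large $N$. Then $\varphi^{2/\varepsilon}$ maps $S_h^N(c-\varepsilon)$ into its subset $S_h^N(c+\varepsilon)$, so these sets have the same index. Thus $|c_k^N(h)-c|\geq\varepsilon$ for all large $N$, which contradicts the definition of $c$.
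\end{proof}

The following is the Lusternik--Schnirelmann step. It is important that the gap does not depend on $h$.

\begin{proposition}\label{prp:gap}
Let $\rho$ and $\kappa$ be as in Lemma \ref{lem:shell}. Then $c_{k+1}(h)\geq c_k(h)+\kappa\rho$ for all $h\in\Adm_s$ and $1\leq k<r$.
\end{proposition}
\begin{proof}
Suppose not. By positivity, we can choose $0<a<c_k(h)\leq c_{k+1}(h)<b$ with $b-a<\kappa\rho$. There is $\varepsilon>0$ such that, for all large $N$,
\begin{equation}\label{eq:away}
 \|\nabla_N\Act_h\|\geq\varepsilon\quad\text{on}\quad E_N\cap\{a\leq\Act_h\leq b\}\cap\{d\geq\rho\}.
\end{equation}
Indeed, Lemma \ref{lem:compact} would otherwise give a loop in $K\setminus K_*=K_0$ of action at least $a$, contrary to \eqref{eq:contractible}. Fix $N\geq N_0$ for which \eqref{eq:away} holds and $a<c_k^N(h)\leq c_{k+1}^N(h)<b$. Set $t_0\coloneqq(b-a)/\varepsilon^2$. We claim that
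\begin{equation}\label{eq:deform}
 \varphi^{t_0}\big(S_h^N(a)\big)\subset S_h^N(b)\cup\big(E_N\cap\{d<2\rho\}\big).
\end{equation}

Let $z\in S_h^N(a)$ and assume that $\Act_h(\varphi^{t_0}z)\leq b$. During $[0,t_0]$, the action along the trajectory of $z$ stays in $(a,b]$, so it grows by less than $b-a=\varepsilon^2t_0$. By \eqref{eq:away}, the trajectory meets $\{d<\rho\}$. To reach $\{d\geq2\rho\}$ afterwards, it would have to travel a length of at least $\rho$ inside $\{\rho\leq d\leq2\rho\}$. By Lemma \ref{lem:shell}, this would increase the action by at least $\kappa\rho>b-a$. So $d(\varphi^{t_0}z)<2\rho$, which proves \eqref{eq:deform}. We arrive at the contradiction
\begin{align*}
 nN-k+1&\leq\ind S_h^N(a)&&[\text{since }a<c_k^N(h)]\\
 &\leq\ind S_h^N(b)+1&&[\text{by \eqref{eq:deform} and Lemmas \ref{lem:index} and \ref{lem:shell}}]\\
 &\leq nN-k&&[\text{since }c_{k+1}^N(h)<b].\qedhere
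\end{align*}
\end{proof}

\section{Computations}
\label{sec:computations}

\subsection{Ellipsoids}

\begin{theorem}\label{thm:count}
Let $\beta_1,\dots,\beta_n\in\R_{>0}\setminus\Z$ and let $L\subset\CC^n$ be a Lagrangian torus on which $\sum_j\beta_j\mu_j<T$. Then $[0,T]$ contains at least $\sum_j\lfloor\beta_j\rfloor$ elements of $\Gamma(L)$.
\end{theorem}
\begin{proof}
We use the notation of Section \ref{sec:action}. For $s>T+1$, let $C_k(s)$ be the $k$th minimax value of the profile $y\mapsto s\min\{y,1\}$. By Lemma \ref{lem:minimax}, $C_k$ is continuous and nonincreasing, with values in $[0,T]$.

We first choose $s$. Consider the countable set $\Lambda\coloneqq\{\lambda(\gamma)+|\gamma|\mid\gamma\in\Z^n\}$, and let
\[
 Z_k\coloneqq\{s>T+1\mid C_k(s)+s\in\Lambda\}.
\]
This is a countable union of level sets of $s\mapsto C_k(s)+s$. Each level set has only countably many isolated points, and at its other points $C_k'=-1$ whenever the derivative exists. A monotone function is differentiable almost everywhere, so $C_k'=-1$ almost everywhere on $Z_k$. Since $\int|C_k'|\leq T$, the set $Z_k$ has measure at most $T$. We can therefore fix $s>T+1$ outside $Z_1\cup\dots\cup Z_r$ such that $s\neq|\gamma|$ for all $\gamma\in\Z^n$.

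For large $\nu$, choose $h_\nu\in\Adm_s$ with $h_\nu'=s$ on $[1/\nu,1-1/\nu]$. Then $h_\nu(y)\to s\min\{y,1\}$ uniformly, so $c_k(h_\nu)\to C_k(s)$. By Proposition \ref{prp:gap}, the numbers $C_1(s),\dots,C_r(s)$ are distinct.

It remains to show that $C_k(s)\in\Gamma(L)$. By Lemmas \ref{lem:minimax} and \ref{lem:actions}, there are $\gamma_\nu\in\Z^n$ and $y_\nu\in[0,1]$ with
\[
 c_k(h_\nu)=\lambda(\gamma_\nu)+y_\nu|\gamma_\nu|-h_\nu(y_\nu),\qquad|\gamma_\nu|=h_\nu'(y_\nu)\leq s.
\]
Since $|\gamma_\nu|\neq s$, we have $y_\nu\notin[1/\nu,1-1/\nu]$. Along a subsequence, $\gamma_\nu=\gamma$ is constant and $y_\nu$ tends to $0$ or to $1$. If $y_\nu\to1$, then $C_k(s)=\lambda(\gamma)+|\gamma|-s$, contrary to $s\notin Z_k$. So $y_\nu\to0$ and $C_k(s)=\lambda(\gamma)$.
\end{proof}

\begin{corollary}\label{cor:average}
Let $w_1,\dots,w_n\geq0$ have sum $1$. Every Lagrangian torus $L\subset\CC^n$ satisfies
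\[
 \Amin(L)\leq\max_L\sum_jw_j\mu_j.
\]
\end{corollary}
\begin{proof}
The right-hand side is continuous in $w$, so we may assume that all $w_j>0$. Let $M$ be any number greater than the right-hand side. Take $t>n+1$ such that no $tw_j$ is an integer. By Theorem \ref{thm:count} with $\beta_j=tw_j$, the group $\Gamma(L)$ has at least $t-n$ elements in $[0,tM]$. The difference of two of them lies in $(0,tM/(t-n-1)]$. Letting $t\to\infty$, we obtain $\Amin(L)\leq M$ from \eqref{eq:amin}.
\end{proof}

\subsection{Toric domains}

We now replace the average in Corollary \ref{cor:average} by a minimum.

\begin{theorem}\label{thm:maxmin}
Every Lagrangian torus $L\subset\CC^n$ satisfies $\Amin(L)\leq\max_L\min_j\mu_j$.
\end{theorem}
\begin{proof}
Let $\max_L\min_j\mu_j<a<b$. It suffices to show that $\Amin(L)\leq b$. Apply the map of Lemma \ref{lem:push} in each coordinate, with $R$ large and $\varepsilon$ small. This does not change $\Gamma(L)$, so we may assume that $L\subset(\CC^*)^n$ and that still $\min_j\mu_j<a$ on $L$. Let $M\coloneqq\max_L\pi|z|^2$ and $m\in\Z_{\geq1}$.

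\emph{Step 1: lifting the torus.} Write points of $(\CC^n)^{m+1}$ as $(z^0,\dots,z^m)$. In the coordinates $(x,\theta)$, define an embedding $L\times(\TT^n)^m\to(\CC^n)^{m+1}$ by
\[
 \big((x,\theta),\theta^1,\dots,\theta^m\big)\longmapsto\big((x,\theta-\theta^1-\dots-\theta^m),(x,\theta^1),\dots,(x,\theta^m)\big).
\]
It pulls back the form $\lambda$ of $(\CC^n)^{m+1}$ to $\sum_jx_j\,\dd\theta_j$, that is, to the pullback of the closed form $\lambda|_L$. Its image $L_m$ is therefore a Lagrangian torus with $\Gamma(L_m)=\Gamma(L)$. On $L_m$ we have $\mu(z^0)=\dots=\mu(z^m)\in\mu(L)$.

\emph{Step 2: permuting the coordinates.} Choose pairwise disjoint closed intervals $I_1,\dots,I_m\subset(a,b)$ of positive length. Let $\chi_k\colon\R\to[0,1]$ be smooth, equal to $1$ to the left of $I_k$ and equal to $0$ to the right of $I_k$. Define
\[
 \chi_{k,j}(x)\coloneqq\chi_k(x_j)\prod_{l<j}\big(1-\chi_k(x_l)\big),\qquad
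 F\coloneqq\frac\pi4\sum_{k=1}^m\sum_{j=2}^n\chi_{k,j}\big(\mu(z^0)\big)\,|z^k_1-z^k_j|^2.
\]
The Hamiltonian $F$ is invariant under rotating any coordinate of $z^0$, and under multiplying any $z^k$ by a unit complex number. Its flow therefore preserves $\mu(z^0)$ and each $|z^k|$, and in particular it is complete. Let $\psi$ be the time one map.

Consider a point of $L_m$ and let $x\coloneqq\mu(z^0)$. Call $k\in\{1,\dots,m\}$ \textbf{good} if no coordinate of $x$ lies in $I_k$. Since the intervals are disjoint, at most $n$ values of $k$ are not good.

Suppose that $k$ is good. As $\min_jx_j<a$, there is a first index $j$ such that $x_j$ lies to the left of $I_k$. Then $\chi_{k,j}(x)=1$, and $\chi_{k,l}(x)=0$ for $l\neq j$. If $j=1$, the flow fixes $z^k$. Otherwise $z^k$ follows the flow of $\frac\pi4|z^k_1-z^k_j|^2$, which fixes $z^k_1+z^k_j$ and multiplies $z^k_1-z^k_j$ by $e^{\pi it}$. At time one, $z^k_1$ and $z^k_j$ have been exchanged. In both cases, the image of our point under $\psi$ has $\pi|z^k_1|^2=x_j<b$.

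If $k$ is not good, the image still has $\pi|z^k_1|^2\leq\pi|z^k|^2\leq M$.

\emph{Step 3: averaging.} We apply Corollary \ref{cor:average} in $\CC^{n(m+1)}$, with weight $1/m$ on each of $z^1_1,\dots,z^m_1$ and weight $0$ on the other coordinates:
\begin{align*}
 \Amin(L)&=\Amin(\psi(L_m))&&[\text{by Step 1 and \eqref{eq:amin}}]\\
 &\leq\max_{\psi(L_m)}\frac1m\sum_{k=1}^m\pi|z^k_1|^2&&[\text{by Corollary \ref{cor:average}}]\\
 &\leq b+\frac{nM}{m}&&[\text{by Step 2}].
\end{align*}
Since $M$ does not depend on $m$, we conclude by letting $m\to\infty$.
\end{proof}

\begin{theorem}\label{thm:main}
Every convex or concave toric domain $X_\Omega\subset\CC^n$ satisfies $c_L(X_\Omega)=\delta_\Omega$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:down}, $X_\Omega$ is contractible, so \eqref{eq:amin} applies to tori in $X_\Omega$. For $0<a<\delta_\Omega$, the same lemma shows that the Lagrangian torus $\mu^{-1}(a,\dots,a)$ lies in the interior of $X_\Omega$. Its period group is $a\Z$. Hence $c_L(X_\Omega)\geq\delta_\Omega$. Conversely, every Lagrangian torus $L\subset X_\Omega$ satisfies
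\begin{align*}
 \Amin(L)&\leq\max_L\min_j\mu_j&&[\text{by Theorem \ref{thm:maxmin}}]\\
 &\leq\delta_\Omega&&[\text{by Lemma \ref{lem:down}}].\qedhere
\end{align*}
\end{proof}

\begin{remark}
This proof uses only the first conclusion of Lemma \ref{lem:down}. It therefore applies to every $\Omega\subset\R^n_{\geq0}$ with $\delta_\Omega>0$ which is closed under decreasing coordinates, whether or not it is bounded. Examples are the cylinder $\{\mu_1\leq\delta\}$ and the nondisjoint union of cylinders $\{\min_j\mu_j\leq\delta\}$.
\end{remark}

\end{document}
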